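\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\N{{\mathbb N}}
\def\Re{\operatorname{Re}}
\def\osc{\operatorname{osc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\begin{document}
\title[The Michelson--Sivashinsky equation]{Completeness of the pole decomposition for the Michelson--Sivashinsky equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B41, 35B42, 47B35, 80A25}
\keywords{Flame fronts, pole decomposition, Hankel operators, global attractors}

\begin{abstract}
We study the Michelson--Sivashinsky equation for flame fronts,
$$\partial_t\phi+\tfrac12(\partial_x\phi)^2=\nu\partial_x^2\phi+|D|\phi ,$$
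on the circle, by rewriting it as a linear equation for a Hankel operator. We prove that its pole solutions are complete: every solution is exponentially asymptotic to an exact solution with finitely many poles. The global attractor consists of pole solutions, and its dimension is the number of unstable modes. Every front has a mean speed, which belongs to an explicit finite set and is bounded independently of $\nu$. We also exclude self-acceleration, for planar and for expanding fronts.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
In \cite{GG}, G\'erard and Grellier analysed the cubic Szeg\"o equation through the Hankel operator whose symbol is the solution. The nonlinearity acts on this operator by composition, so that the operator obeys a linear equation, of Lax type. Invariant manifolds of rational functions follow, together with explicit laws for the product of the poles. The method has since been carried to half-wave maps \cite{GL1,GL2} and to a damped Szeg\"o equation \cite{GG2}.

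Here we note a similar structure in an equation which is far from any Hamiltonian system,
\begin{equation}\label{MS}
\partial_t\phi+\tfrac12(\partial_x\phi)^2=\nu\partial_x^2\phi+|D|\phi,\qquad x\in\T=\R/2\pi\Z ,
\end{equation}
where $\phi$ is real, $\nu>0$ and $D=-i\partial_x$. This is the model of Michelson and Sivashinsky \cite{S,MiS} for the Darrieus--Landau instability of a premixed flame. The front is the graph of $\phi$, and $1/\nu$ is proportional to the width of the channel. Near the flat front, the modes $\pm k$ grow at the rate
$$\lambda_k=\lambda(k),\qquad \lambda(\xi):=\xi-\nu\xi^2\le \frac1{4\nu}.$$
We equip $\T$ with the measure $dx/2\pi$, and write $\langle f\rangle$ for the mean and $\|f\|$ for the $L^2$ norm. The slope $u=\partial_x\phi$ solves a closed equation. The speed gained by the front through wrinkling is
\begin{equation}\label{speed}
-\frac d{dt}\langle\phi\rangle=\frac12\|u\|^2 .
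\end{equation}

\subsection{Pole solutions}
Lee and Chen \cite{LC} and Thual, Frisch and H\'enon \cite{TFH} found that \eqref{MS} has exact solutions of the following form.

\begin{definition}
A pole solution of degree $N$ is a solution of \eqref{MS} such that
\begin{equation}\label{poles}
\phi(t,x)=\langle\phi(t)\rangle-2\nu\sum_{j=1}^N\log|1-p_j(t)e^{ix}|^2,\qquad 0<|p_j(t)|<1 .
\end{equation}
We denote by $\mathcal P_N$ the set of slopes of the functions of the form \eqref{poles} with degree at most $N$.
\end{definition}

The $p_j$ obey ordinary differential equations, and their number does not change. In \cite{TFH} the poles are shown to attract each other towards a vertical line. Steady \emph{coalescent} states, with all their poles on one such line, exist there for $\nu(2N-1)<1$. Vaynblat and Matalon \cite{VM} showed that the one with the most poles is the linearly stable one. Many other steady pole solutions are known \cite{GM,De}.

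Pole solutions are very special data, and it has long been debated whether they describe the general solution. For small $\nu$, simulations show new cusps appearing without end, and speeds above that of the coalescent state \cite{GS,RAS}. For expanding flames they show an acceleration, which was compared with the experimental law $t^{3/2}$ \cite{FSF}. These effects have been attributed both to the equation itself \cite{RAS,FSF} and to the amplification of numerical noise \cite{J,OGKP,Ka}. Two mathematical questions result.
\begin{itemize}
\item Do the pole solutions account for the large time behavior of \emph{all} solutions?
\item Is the speed of a general solution bounded independently of the width of the channel?
\end{itemize}

The closest rigorous work that we know for general data is due to Granero-Belinch\'on and Hunter \cite{GH}. For a family of equations containing \eqref{MS}, they prove global existence, analyticity in a strip and the existence of a compact attractor, with bounds that grow as $\nu\to0$. The second question is the analogue of a well-known conjecture for the Kuramoto--Sivashinsky equation, proved up to a logarithmic factor in \cite{O,GJO}. To our knowledge, neither question had been answered for \eqref{MS}.

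\subsection{The Hankel formalism}
Set $z=e^{ix}$. Let $L^2_+$ be the Hardy space, spanned by the $z^k$, $k\ge0$, and let $\Pi$ be the orthogonal projector onto it. As in \cite{GG}, the Hankel and Toeplitz operators with symbol $f$ are
$$H_f(h)=\Pi(f\overline h),\qquad T_f(h)=\Pi(fh),\qquad h\in L^2_+ .$$
The symbol that we use is the Cole--Hopf transform \cite{C,H} of the front,
$$\tau=e^{-\phi/2\nu}.$$
This substitution does not linearize \eqref{MS}. However, we shall see that $H_\tau$ obeys a linear equation in which the solution enters only through a strictly triangular Toeplitz operator. The spectrum of $H_\tau$ is not conserved, in contrast with \cite{GG}. What stays fixed is the spectrum $\{\lambda_k\}$ of the generator, and this is enough to govern the large time behavior.

\subsection{Main results}
A solution always means a solution with arbitrary real data in $H^1(\T)$; see Section~\ref{sCauchy}. Our first result answers the first question.

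\begin{theorem}\label{complete}
Let $\nu>0$.
\begin{enumerate}
\item Every solution has, at every time $t>0$, an expansion \eqref{poles} with $N\le\infty$ and $\sum_j|p_j(t)|<\infty$.
\item For every $\gamma>0$ there exist $K,t_0,C$, depending only on $\nu$ and $\gamma$, with the following property. For every solution $\phi$, there is a pole solution $\tilde\phi$ of degree at most $K$, defined for $t\ge t_0$, such that
$$\|\phi(t)-\tilde\phi(t)\|_{C^1}\le Ce^{-\gamma t},\qquad t\ge t_0 .$$
\end{enumerate}
\end{theorem}

Let $M$ be the number of positive integers less than $1/\nu$. The flat front then has $2M$ real unstable directions.

\begin{theorem}\label{attractor}
Every solution defined on an interval $(-\infty,T)$ is a pole solution of degree at most $M$. The global attractor $\mathcal A$ of the equation for $u$ is contained in $\mathcal P_M$, and contains a neighborhood of $0$ in $\mathcal P_M$. Its Hausdorff and box dimensions are equal to $2M$.
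\end{theorem}

The answer to the second question is that the speed is quantized.

\begin{theorem}\label{quantized}
For every solution there exist an integer $N\in[0,1/\nu]$ and $\delta>0$ such that, as $t\to+\infty$,
$${\rm dist}_{L^2}(u(t),\mathcal P_N)=O(e^{-\delta t}),\qquad \phi(t,x)=-2\nu N(1-\nu N)\,t+O(\log t),$$
uniformly in $x$. If $1/\nu\notin\N$, the last remainder is $O(1)$. In particular,
$$\lim_{T\to\infty}\frac1T\int_0^T\|u(t)\|^2dt=4\nu N(1-\nu N)\le1 .$$
Each of these values is attained by a steady front.
\end{theorem}

The constant $1$ is optimal. We next give bounds that hold over every time interval. They are invariant under the scaling that changes the period, so they hold with the same constants in a channel of any width.

\begin{theorem}\label{uniform}
Let $\nu>0$ and $T>0$.
\begin{enumerate}
\item Every solution, with data $\phi_0$, satisfies
$$\max\phi_0-\min\phi(T)\le8\osc\phi_0+36\,T,\qquad\int_0^T\|u\|^2dt\le16\osc\phi_0+72\,T .$$
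\item On the global attractor, $\|\phi-\langle\phi\rangle\|\le4$ and
$$\int_t^{t+T}\|u\|^2ds\le T+4\log(1+T)+14 .$$
\end{enumerate}
\end{theorem}

The model of \cite{FSF} for the radius $r(t,x)$ of an expanding flame reads, in suitable units and with a constant $\alpha>0$,
\begin{equation}\label{FSF}
\partial_tr=1+\frac{(\partial_xr)^2}{2R^2}+\frac{\nu\,\partial_x^2r}{R^2}+\frac\alpha R|D|r,\qquad R(t)=\langle r(t)\rangle .
\end{equation}

\begin{theorem}\label{expanding}
Every smooth solution of \eqref{FSF} on $[0,\infty)\times\T$ with $R(0)>0$ satisfies
$$\limsup_{t\to\infty}\frac1t\max_xr(t,x)\le1+\frac{\alpha^2}2 .$$
\end{theorem}

Thus neither model produces self-acceleration in the absence of noise. Finally, for a sinusoidal front we obtain the whole scenario of \cite{TFH}, however wide the channel is.

\begin{theorem}\label{sinus}
Assume $1/\nu\notin\N$ and $\phi_0=a\cos x$ with $a\ne0$. Then $u(t)$ converges in $C^\infty$ to a coalescent steady state, whose degree $N$ is determined by $\nu(2N-1)<1<\nu(2N+1)$.
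\end{theorem}

We do not prove that every solution converges to a steady state, nor that the coalescent state attracts generic data. Theorem~\ref{complete} reduces the former problem to a finite system of ordinary differential equations, whose general dynamics we leave open.

\section{The Cauchy problem}\label{sCauchy}
The Cauchy theory is that of the viscous Burgers equation, and we only recall it; see also \cite{GH}. Let $A=|D|-\nu D^2$. The estimate $\|e^{tA}\partial_xf\|\le Ct^{-3/4}\|f\|_{L^1}$, $0<t\le1$, gives local wellposedness for $u$ in $L^2$, and smoothness for $t>0$. Since $\frac12\frac d{dt}\|u\|^2=\sum_k\lambda_{|k|}|\hat u(k)|^2$, we have
\begin{equation}\label{energy}
\|u(t)\|\le e^{(t-s)/4\nu}\|u(s)\|,\qquad s\le t .
\end{equation}
The mean of $\phi$ is recovered from \eqref{speed}. Hence every real $\phi_0\in H^1$ gives a unique solution $\phi\in C([0,\infty),H^1)$, which depends continuously on $\phi_0$. It is smooth for $t>0$, and up to $t=0$ if $\phi_0$ is smooth.

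Throughout the paper we set
$$\psi=-\frac\phi{2\nu},\qquad m=\langle\psi\rangle,\qquad\tau=e^\psi=\sum_{k\in\Z}c_kz^k .$$
Equation \eqref{MS} is equivalent to each of the equations
\begin{equation}\label{tau}
\partial_t\psi=\nu\big(\partial_x^2\psi+(\partial_x\psi)^2\big)+|D|\psi,\qquad
\partial_t\tau=\nu\partial_x^2\tau+\tau|D|\psi .
\end{equation}
We have $c_{-k}=\overline{c_k}$. The positivity of $\tau$, Jensen's inequality and \eqref{tau} give
\begin{equation}\label{basic}
|c_k|\le c_0,\qquad e^m\le c_0,\qquad\dot m=\nu\|\partial_x\psi\|^2=\frac{\|u\|^2}{4\nu}\ge0 .
\end{equation}

\section{A linear equation for the Hankel operator}\label{sHankel}
We introduce the function
$$V=2\Pi(D\psi)=\sum_{j\ge1}V_jz^j,\qquad V_j=2j\hat\psi(j),$$
and, for an operator $H$ on $L^2_+$, the notation $\mathcal DH=DH+HD$.

\begin{theorem}\label{lax}
A smooth real function $\phi$ solves \eqref{MS} if and only if, on polynomials,
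\begin{equation}\label{evolH}
\frac d{dt}H_\tau=(\mathcal D-\nu\mathcal D^2)H_\tau+T_{\overline V}H_\tau .
\end{equation}
\end{theorem}

\begin{proof}
Since $\psi$ is real, $|D|\psi=D\psi+\overline V=-D\psi+V$. Moreover $\tau D\psi=D\tau$. Therefore
\begin{equation}\label{twoforms}
\nu\partial_x^2\tau+\tau|D|\psi=(D-\nu D^2)\tau+\overline V\tau=\nu\partial_x^2\tau+i\partial_x\tau+V\tau .
\end{equation}
The matrix of $H_f$ has entries $\hat f(j+k)$, so that $H_{Df}=\mathcal DH_f$. Since $\overline V$ has only negative frequencies, $\Pi(\overline V(1-\Pi)g)=0$ for every $g$, and so $H_{\overline V\tau}=T_{\overline V}H_\tau$. The difference of the two sides of \eqref{evolH} is thus the Hankel operator with symbol $\partial_t\tau-\nu\partial_x^2\tau-\tau|D|\psi$. This symbol is real, so it vanishes if and only if its Hankel operator does.
\end{proof}

Consequently, each column $h_K=H_\tau(z^K)=\sum_{k\ge0}c_{K+k}z^k$ satisfies its own linear equation,
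\begin{equation}\label{column}
\partial_th_K=\big(\lambda(D+K)+T_{\overline V}\big)h_K .
\end{equation}
In coordinates,
\begin{equation}\label{triangular}
\dot c_k=\lambda_kc_k+\sum_{j\ge1}\overline{V_j}\,c_{k+j} .
\end{equation}
The system is triangular, and its diagonal does not depend on the solution. Exponential weights, used in the manner of \cite{FT}, make the off-diagonal part small. For $y\ge0$, set
$$\Theta_K(t,y)=\|e^{yD}h_K(t)\|,\qquad v(t,y)=\sum_{j\ge1}|V_j(t)|e^{-jy}.$$
Then $e^{yD}T_{\overline V}e^{-yD}$ has norm at most $v(t,y)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{vbound}
v(t,y)\le2e^{-y}\|\partial_x\psi(t)\|,\qquad y\ge1 .
\end{equation}

\begin{lemma}\label{entire}
Locally uniformly in $t>0$, we have $|c_k(t)|\le Ce^{-ck^2}$ with some $c>0$. In particular $\tau(t,\cdot)$ is entire. For $y\ge0$ and $K\ge0$,
\begin{equation}\label{weighted}
\frac12\partial_t\Theta_K^2\le\sum_{k\ge0}\lambda_{K+k}\,e^{2ky}|c_{K+k}|^2+v(t,y)\,\Theta_K^2 .
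\end{equation}
\end{lemma}

\begin{proof}
Fix $s>0$, $b\ge0$ and $n\in\N$. For $t\ge s$, let $W$ be the Fourier multiplier on $L^2_+$ with symbol $\exp(b(t-s)\min(k,n))$. This symbol is bounded and nondecreasing in $k$, so $\|WT_{\overline V}W^{-1}\|\le v(t,0)$. By \eqref{column},
$$\frac d{dt}\log\|Wh_0\|\le\max_{k\ge0}(\lambda_k+bk)+v(t,0)\le\frac{(1+b)^2}{4\nu}+v(t,0).$$
The function $v(t,0)$ is locally bounded for $t>0$, because $\psi$ is smooth. Letting $n\to\infty$, we get
$$|c_k(t)|\le C\exp\Big((t-s)\Big(\frac{(1+b)^2}{4\nu}-bk\Big)\Big),$$
where $C$ is independent of $b$ and $k$, and locally bounded in $t$. For $k\ge1/2\nu$, the choice $b=2\nu k-1$ gives $|c_k(t)|\le Ce^{(t-s)\lambda_k}$. We may therefore differentiate $\Theta_K^2$ term by term, and \eqref{weighted} follows from \eqref{column}.
\end{proof}

A positive function with Gaussian decay of its Fourier coefficients is a product $e^m\prod_j|1-p_jz|^2$ with $\sum|p_j|<\infty$. We prove this in Appendix~1. Lemma~\ref{entire} thus gives the first assertion of Theorem~\ref{complete}.

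\section{Invariant finite dimensional submanifolds}\label{sInvariant}

\subsection{The manifold $\mathcal P_N$}
By the Fej\'er--Riesz theorem, $\phi$ has the form \eqref{poles} if and only if $\tau$ is a positive trigonometric polynomial of degree $N$. Hence $u\in\mathcal P_N$ if and only if $H_\tau(z^{N+1})=0$. The ratios $c_k/c_0$, $1\le k\le N$, range over an open convex subset of $\C^N$, and make $\mathcal P_N$ a smooth submanifold of $L^2$ of real dimension $2N$.

Inequality \eqref{weighted} with $y=0$ and $K=N+1$ shows that $\mathcal P_N$ is forward invariant. This recovers the pole solutions of \cite{LC,TFH}. On $\mathcal P_N$, equation \eqref{triangular} gives
\begin{equation}\label{top}
c_N=(-1)^Ne^mp_1\cdots p_N,\qquad\dot c_N=\lambda_Nc_N ,
\end{equation}
which is the counterpart of the law for $p_1\cdots p_N$ in \cite[Section 4]{GG}.

\subsection{Bounds independent of the data}

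\begin{proposition}\label{universal}
For every solution, every $t\ge2$ and every $y\ge0$,
$$\Theta_0(t,y)\le C(\nu,y)\,e^{m(t)},\qquad\|\partial_x\psi(t)\|\le C(\nu).$$
\end{proposition}

\begin{proof}
It is enough to treat $y\ge1$. Set $\Xi=\log\Theta_0-m$ and $\xi=\log(\Theta_0/c_0)$. Since $m\le\log c_0\le\max\psi\le m+2\|\partial_x\psi\|$, we have
$$0\le\xi\le\Xi\le\xi+2\|\partial_x\psi\| .$$
The numbers $\pi_k=e^{2ky}|c_k|^2/\Theta_0^2$, $k\ge0$, have sum $1$. By \eqref{basic}, $\pi_k\le e^{2ky-2\xi}$. The indices $k\le(\xi-1)/y$ therefore carry a mass at most $2e^{-2}<\frac12$. As $\lambda_k\le\frac1{2\nu}-\frac\nu2k^2$, it follows that
$$\sum_{k\ge0}\lambda_k\pi_k\le\frac1{2\nu}-\frac\nu{4y^2}(\xi-1)_+^2 .$$
We combine this with \eqref{weighted}, \eqref{vbound} and \eqref{basic}:
\begin{align*}
\dot\Xi&\le\frac1{2\nu}-\frac\nu{4y^2}(\xi-1)_+^2+\|\partial_x\psi\|-\nu\|\partial_x\psi\|^2\\
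&\le C-c\,\Xi^2-\frac\nu2\|\partial_x\psi\|^2 ,
\end{align*}
where $c,C>0$ depend only on $\nu$ and $y$. Comparison with a Riccati equation gives $\Xi(t)\le C(1+1/t)$, whatever the data. Now take $y=1$ and integrate the same inequality over $[t-1,t]$. We find $\int_{t-1}^t\|\partial_x\psi\|^2\le C$ for $t\ge2$, and we conclude by \eqref{energy}.
\end{proof}

In particular $|\psi-m|\le C$ for $t\ge2$. The functions $e^{-m(t)}\tau(t)$, for $t\ge2$ and all solutions, thus lie in a set $\mathcal B$ which is compact in $C^\infty(\T)$ and consists of positive functions.

\begin{corollary}\label{tail}
Let $\Lambda_K=\max_{k\ge K}\lambda_k$ and $\varepsilon>0$. For every solution and $2\le s\le t$,
$$\sum_{k\ge K}(1+k)|c_k(t)|\le C(\nu,K,\varepsilon)\,e^{m(s)}\,e^{(\Lambda_K+\varepsilon)(t-s)} .$$
\end{corollary}

\begin{proof}
By \eqref{vbound} and Proposition~\ref{universal}, we can choose $y\ge1$, depending only on $\nu$ and $\varepsilon$, such that $v(t,y)\le\varepsilon$ for $t\ge2$. Then \eqref{weighted} gives
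$$\Theta_K(t,y)\le e^{(\Lambda_K+\varepsilon)(t-s)}\Theta_K(s,y).$$
The sum to be estimated is at most $C_K\Theta_K(t,y)$, and $\Theta_K(s,y)\le\Theta_0(s,y)\le Ce^{m(s)}$.
\end{proof}

\subsection{Approximation by exact pole solutions}
We prove the second assertion of Theorem~\ref{complete}. The last step is the Lyapunov--Perron argument familiar from the theory of inertial manifolds \cite{FST}.

Let $\mathcal W$ be the algebra of real functions with finite norm $\|f\|_{\mathcal W}=\sum_k(1+|k|)|\hat f(k)|$. We write \eqref{tau} as
$$\partial_t\tau=A\tau+\mathcal N(\tau),\qquad\mathcal N(\tau)=\tau|D|\log\tau-|D|\tau .$$
The map $\mathcal N$ is homogeneous of degree one. It loses no derivative: by Appendix~2, it is smooth from the positive functions of $\mathcal W$ into $\mathcal W$.

Adding a constant to $\phi$, we assume $m(2)=0$, so that $m(t)\ge0$ for $t\ge2$. By homogeneity and the compactness of $\mathcal B$, there exist $\eta,\ell>0$, depending only on $\nu$, with the following property. For $t\ge2$, the ball of $\mathcal W$ with center $\tau(t)$ and radius $\eta$ consists of positive functions, and $\mathcal N$ and $\log$ are $\ell$-Lipschitz on it.

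Since $\lambda_K-\lambda_{K+1}=\nu(2K+1)-1$, we can choose $K>1/\nu$ such that
$$\mu:=\lambda_{K+1}+1\le-\gamma,\qquad\lambda_K-\mu\ge2\ell .$$
Let $S_K$ be the projector onto the frequencies $|k|\le K$. By Corollary~\ref{tail},
$$\|(1-S_K)\tau(t)\|_{\mathcal W}\le C_0e^{\mu t},\qquad t\ge2 .$$
Fix $t_0\ge2$ with $2C_0e^{\mu t_0}<\eta$. Consider the continuous functions $w:[t_0,\infty)\to\mathcal W$ such that $\sup_te^{-\mu t}\|w(t)\|_{\mathcal W}\le2C_0$, and the equation
$$w(t)=-(1-S_K)\tau(t)-\int_t^\infty e^{(t-s)A}S_K\big[\mathcal N(\tau+w)-\mathcal N(\tau)\big](s)\,ds .$$
We have $\lambda_K=\min_{0\le k\le K}\lambda_k$, so $e^{(t-s)A}S_K$ has norm at most $e^{\lambda_K(t-s)}$ for $s\ge t$. The right hand side is therefore a contraction of ratio $\ell/(\lambda_K-\mu)\le\frac12$, and it preserves the ball considered. Let $w$ be its fixed point.

The function $\tilde\tau=\tau+w$ is a positive trigonometric polynomial of degree at most $K$, and
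$$\partial_t\tilde\tau=A\tilde\tau+S_K\mathcal N(\tilde\tau).$$
By the first identity in \eqref{twoforms}, the real function $A\tilde\tau+\mathcal N(\tilde\tau)$ has no frequency above $K$. Hence $S_K$ can be dropped, and $\tilde\phi=-2\nu\log\tilde\tau$ is a pole solution. Finally,
$$\|\phi(t)-\tilde\phi(t)\|_{\mathcal W}\le4\nu\ell\, C_0e^{\mu t},$$
and the norm of $\mathcal W$ controls the $C^1$ norm. \qed

\subsection{The global attractor}
We prove Theorem~\ref{attractor}. Let $\phi$ be a solution on $(-\infty,T)$. Proposition~\ref{universal} and Corollary~\ref{tail} then apply at all times. Let $K$ be the smallest integer greater than $1/\nu$, so that $\Lambda_K<0$, and choose $\varepsilon<|\Lambda_K|$. Since $m(s)\le m(t)$, we may let $s\to-\infty$ in Corollary~\ref{tail}. This gives $c_k(t)=0$ for $k\ge K$. If $1/\nu\notin\N$, then $K=M+1$ and the first assertion follows.

Suppose that $n=1/\nu$ is an integer. We must show that $c_n=0$. By \eqref{top}, $c_n$ is constant. If $c_n\neq0$, the bound $|c_n|\le Ce^m$ shows that $m$ is bounded below. By \eqref{basic}, $\|\partial_x\psi\|^2$ is then integrable at $-\infty$. Along some sequence $s_j\to-\infty$, we thus have $e^{-m}\tau\to1$ uniformly, whence $c_ne^{-m(s_j)}\to0$. This is impossible, since $m$ is nondecreasing.

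The semiflow of $u$ on the mean zero functions of $L^2$ is continuous, and maps the whole space into a compact set at time $2$. It therefore has a global attractor $\mathcal A$, which consists of the values of the solutions defined for all $t\in\R$; see \cite[Chapter I]{T}. We have just proved that $\mathcal A\subset\mathcal P_M$. It is a compact subset of this manifold, because $\mathcal B$ is compact.

On $\mathcal P_M$ the equation is a smooth differential system in the coordinates $c_k/c_0$. Its linearization at $u=0$ is diagonal, with the positive entries $\lambda_1,\dots,\lambda_M$. Thus $0$ is a source, and every nearby point of $\mathcal P_M$ lies on an orbit tending to $0$ as $t\to-\infty$. Such points belong to $\mathcal A$, and the statement on the dimensions follows. \qed

\section{The speed of the front}\label{sSpeed}

\begin{proposition}\label{exponent}
For every solution, there exist an integer $N\in[0,1/\nu]$, a complex number $\kappa\neq0$ and $\delta>0$ such that, as $t\to+\infty$,
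$$c_N(t)=\big(\kappa+O(e^{-\delta t})\big)e^{\lambda_Nt},\qquad\sum_{k>N}(1+k)|c_k(t)|=O(e^{(\lambda_N-\delta)t}),$$
and
$$ce^{\lambda_Nt}\le e^{m(t)}\le Cte^{\lambda_Nt}.$$
If $1/\nu\notin\N$, the factor $t$ can be omitted.
\end{proposition}

\begin{proof}
Set
$$\sigma=\limsup_{t\to\infty}\frac{m(t)}t,\qquad\chi_k=\limsup_{t\to\infty}\frac{\log|c_k(t)|}t .$$
By \eqref{basic} and Corollary~\ref{tail} with $K=0$, we have $0\le\sigma<\infty$. Since $e^m\le c_0\le Ce^m$ and $|c_k|\le c_0$, we have $\chi_k\le\chi_0=\sigma$. By Corollary~\ref{tail}, the sum $\sum_{k>1/\nu}(1+k)|c_k|$ decays exponentially. There is consequently a largest index $N$ with $\chi_N=\sigma$. It satisfies $N\le1/\nu$, and for some $\delta>0$,
$$\sum_{k>N}(1+k)|c_k(t)|=O(e^{(\sigma-\delta)t}).$$

The $V_j(t)$ are bounded uniformly in $j$ and $t\ge2$, so \eqref{triangular} gives
$$\dot c_N=\lambda_Nc_N+O(e^{(\sigma-\delta)t}).$$
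If $\lambda_N<\sigma$, this would imply $\chi_N<\sigma$. Hence $\lambda_N\ge\sigma$, and integration from $+\infty$ yields $c_N=\kappa e^{\lambda_Nt}+O(e^{(\sigma-\delta)t})$ for some $\kappa\in\C$. The equality $\chi_N=\sigma$ forces $\kappa\ne0$ and $\lambda_N=\sigma$. The lower bound on $e^m$ follows from $|c_N|\le Ce^m$.

For the upper bound we treat $k=N-1,\dots,0$ in turn, using
$$\dot c_k-\lambda_kc_k=O\Big(\sum_{j>k}|c_j|\Big).$$
If $\lambda_k\le\sigma$, we integrate from $t=2$. If $\lambda_k>\sigma$, we integrate from $+\infty$, which is legitimate because $\chi_k\le\sigma$. At each step $c_k$ inherits the bound on the right hand side, except that a factor $t$ is lost when $\lambda_k=\lambda_N$. That equality means $k+N=1/\nu$, so it occurs at most once, and never if $1/\nu\notin\N$. We conclude by $e^m\le c_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quantized}]
By Proposition~\ref{exponent}, $e^{-m}\|\tau-S_N\tau\|_{\mathcal W}=O(e^{-\delta t})$. Since $e^{-m}\tau\in\mathcal B$, the polynomial $S_N\tau$ is positive for large $t$, and $u(t)$ is exponentially close to $\mathcal P_N$. We also have $\phi=-2\nu m+O(1)$ and $m=\lambda_Nt+O(\log t)$, with remainder $O(1)$ if $1/\nu\notin\N$. The time average of $\|u\|^2$ is given by \eqref{basic}.

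The indices $N=0$ and $N=1/\nu$ give the speed of the flat front. For $0<N<1/\nu$, define $y>0$ by $\tanh y=\nu N$, and let $P=\cosh y-\cos Nx$. Then $|D|\log P=N(1-\sinh y/P)$, so that $\nu P''+P|D|\log P=\lambda_NP$. Hence $\tau=e^{\lambda_Nt}P$ is a steady front with the required speed.
\end{proof}

\begin{corollary}
Let $\phi(t,x)=\Phi(x-ct)-Ut$ be a solution with $\Phi$ nonconstant. Then $\phi$ is a pole solution of some degree $N<1/\nu$, and $c=0$, $U=2\nu N(1-\nu N)$.
\end{corollary}

\begin{proof}
The solution is defined for all times, so Theorem~\ref{attractor} applies. Its top coefficient is $c_N(t)=e^{(U/2\nu-iNc)t}c_N(0)$, and we compare with \eqref{top}.
\end{proof}

\section{Bounds independent of the width}\label{sUniform}

\subsection{A maximum principle in the complex domain}
The function $V$ extends holomorphically to the upper half-plane, where
$$\Re V(t,x+iy)=|D|e^{-y|D|}\psi(t,x).$$
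By Lemma~\ref{entire} and \eqref{twoforms}, the equation
\begin{equation}\label{upper}
\partial_t\tau=\nu\partial_x^2\tau+i\partial_x\tau+V\tau
\end{equation}
holds in this half-plane for $t>0$.

\begin{lemma}\label{maxp}
Let $y=y(t)$ be a positive $C^1$ function on an interval of positive times, and let $X(t)=\log\max_x|\tau(t,x+iy(t))|$. Then $\psi(t,\cdot)\le X(t)$, and for $s\le t$,
\begin{equation}\label{X}
X(t)\le X(s)+\int_s^t\Big(\frac{(1+\dot y)^2}{4\nu}+\max_x\Re V(t',x+iy)\Big)dt' .
\end{equation}
Moreover,
\begin{equation}\label{harnack}
\Re V(t,x+iy)\le\frac{X(t)-e^{-y|D|}\psi(t,x)}y .
\end{equation}
\end{lemma}

\begin{proof}
We have $|\tau(t,x-iy)|=|\tau(t,x+iy)|$. The maximum modulus principle in the periodic strip therefore gives $\psi\le X$. By \eqref{upper}, the function $w(t,x)=\tau(t,x+iy(t))$ solves
$$\partial_tw=\nu\partial_x^2w+i(1+\dot y)\partial_xw+Vw .$$
Hence
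\begin{align*}
(\partial_t-\nu\partial_x^2)|w|^2&\le-2\nu|\partial_xw|^2+2|1+\dot y|\,|\partial_xw|\,|w|+2\Re V\,|w|^2\\
&\le\Big(\frac{(1+\dot y)^2}{2\nu}+2\Re V\Big)|w|^2 ,
\end{align*}
and \eqref{X} follows from the parabolic maximum principle.

Finally, the Poisson kernel $P_y(x)=y/\pi(x^2+y^2)$ of the half-plane satisfies $\partial_yP_y\le P_y/y$. Convolution with the nonnegative function $X(t)-\psi(t,\cdot)$ gives \eqref{harnack}.
\end{proof}

\subsection{Planar fronts}
We prove Theorem~\ref{uniform}, starting with assertion (1). By a small translation in time and continuity in $H^1$, we may assume that Lemma~\ref{entire} holds up to $t=0$. We normalize $\max\phi_0=0$, that is, $\min\psi(0)=0$.

The function $g(t)=e^{-t|D|}\psi(t)$ satisfies
$$\partial_tg-\nu\partial_x^2g=\nu e^{-t|D|}(\partial_x\psi)^2\ge0 .$$
Thus $g\ge0$, and $e^{-y|D|}\psi(t)\ge0$ for every $y\ge t$. On $[0,T]$ we choose $y(t)=2T^{1/4}t^{3/4}$. Then
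$$y(t)\ge t,\qquad\int_0^T(1+\dot y)^2dt=\frac{19}2T,\qquad\int_0^T\frac{dt}y=2 .$$
Letting $s\to0$ in \eqref{X} and using \eqref{harnack}, we obtain
$$X(t)\le\frac{\osc\phi_0}{2\nu}+\frac{19\,T}{8\nu}+\int_0^t\frac{X(t')}{y(t')}\,dt' .$$
By Gronwall's lemma,
$$-\min\phi(T)\le2\nu X(T)\le e^2\Big(\osc\phi_0+\frac{19}4T\Big).$$
This gives the first inequality. The second follows from it and \eqref{speed}.

We turn to assertion (2). On the attractor, $\phi$ has the form \eqref{poles} with $\nu N<1$. Each logarithm in \eqref{poles} has $L^2$ norm at most $\pi/\sqrt3$, whence $\|\phi-\langle\phi\rangle\|\le2\pi/\sqrt3<4$. For a constant height $y>0$, the formulas
$$\tau=e^m\prod_j(1-p_jz)(1-\overline{p_j}/z),\qquad V=-2\sum_j\frac{p_jz}{1-p_jz}$$
give
$$m\le X\le m+N(y+\log4),\qquad\Re V(t,x+iy)\le2Ne^{-y}.$$
By \eqref{X},
$$m(t+T)-m(t)\le\frac T{4\nu}+N\big(y+\log4+2Te^{-y}\big).$$
We take $y=\log(1+T)$, multiply by $4\nu$, and use \eqref{basic}. \qed

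\subsection{Expanding fronts}
We prove Theorem~\ref{expanding}. In this subsection $\psi=(r-t)/2\nu$, and $\tau,m,V$ are defined from $\psi$ as before. The mean of \eqref{FSF} gives $\dot R\ge1$. Hence $R\ge t$ and $m\ge0$. The identities \eqref{twoforms} turn \eqref{FSF} into
$$\partial_t\tau=\frac\nu{R^2}\partial_x^2\tau+\frac\alpha R\big(D\tau+\overline V\tau\big)=\frac\nu{R^2}\partial_x^2\tau+\frac\alpha R\big(i\partial_x\tau+V\tau\big).$$
The coefficients are positive and continuous in time. The proof of Lemma~\ref{entire} thus applies, and $\tau$ is entire for $t>0$.

Fix a constant height $y>\max(1,3\alpha)$. The proof of Lemma~\ref{maxp} gives
$$X(t)\le X(s)+\int_s^t\Big(\frac{\alpha^2}{4\nu}+\frac\alpha R\max_x\Re V(t',x+iy)\Big)dt' .$$
The kernel of $e^{-y|D|}$ on $\T$ is bounded by $\coth(y/2)\le3$. By \eqref{harnack},
$$\Re V\le\frac{3(X-m)}y\le\frac{3X}y .$$
With $\varepsilon=3\alpha/y<1$, we get
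$$X(t)\le X(1)+\int_1^t\Big(\frac{\alpha^2}{4\nu}+\frac\varepsilon{t'}X(t')\Big)dt',$$
and therefore
$$\limsup_{t\to\infty}\frac{X(t)}t\le\frac{\alpha^2}{4\nu(1-\varepsilon)} .$$
Since $r\le t+2\nu X$ and $y$ is arbitrarily large, the theorem follows. \qed

\section{The case of a sinusoidal front}\label{sSinus}

\subsection{Aligned poles}
The facts in this subsection go back to \cite{TFH}. We say that a pole configuration of degree $n$ is \emph{aligned} if $p_j=-e^{-y_j}$ with $0<y_1\le\dots\le y_n$. The zeros of $\tau$ are then the points $\pi\pm iy_j$, modulo $2\pi$. As long as they are simple, evaluating \eqref{upper} at these zeros shows that they remain aligned, with
\begin{equation}\label{ode}
\dot y_j=\nu\coth y_j+\nu\sum_{k\ne j}\Big(\coth\frac{y_j-y_k}2+\coth\frac{y_j+y_k}2\Big)-1 .
\end{equation}
This is the system $\dot y=\nabla G(y)$, where
$$G(y)=\sum_j(\nu\log\sinh y_j-y_j)+2\nu\sum_{j<k}\log\Big(\sinh\frac{y_k-y_j}2\,\sinh\frac{y_k+y_j}2\Big).$$
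By \eqref{top}, the $y_j$ stay bounded on bounded time intervals. The function $G$ is nondecreasing along the flow, and tends to $-\infty$ at the walls of the chamber $0<y_1<\dots<y_n$. Hence simple aligned zeros remain simple and aligned for all later times.

The Hessian of $G$ is at most $-\nu\,{\rm diag}(\sinh^{-2}y_j)$. So two aligned solutions of the same degree, whose heights stay below $Y$ for $0\le t\le1$, satisfy
\begin{equation}\label{contract}
|y(1)-y'(1)|\le e^{-\nu/\sinh^2Y}\,|y(0)-y'(0)| .
\end{equation}
By continuous dependence on the data, the invariance of the aligned configurations and \eqref{contract} extend to multiple zeros.

\subsection{Proof of Theorem \ref{sinus}}
After a translation in $x$, we have $\tau(0)=e^{b\cos x}$ with $b>0$. This is the limit in $H^1$ of products $\prod_{j=1}^n(1+b_j\cos x)$, with distinct $b_j$ close enough to $b/n$. These products are aligned. Hence $\phi$ is a limit of aligned pole solutions, on every bounded time interval.

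Let $N$ be given by Proposition~\ref{exponent}, and let $\Omega\subset\mathcal B$ be the set of limit points of $e^{-m(t)}\tau(t)$ as $t\to+\infty$. This set is compact, and the normalized flow maps it onto itself. Since $1/\nu\notin\N$, Proposition~\ref{exponent} shows that its elements are trigonometric polynomials of degree exactly $N$, with $|p_1\cdots p_N|$ bounded below.

Each element of $\Omega$ is a limit of normalized aligned solutions, taken at times $t\ge2$. By Proposition~\ref{universal}, the convergence is locally uniform in $\C$. Hurwitz's theorem shows that the limit is aligned. The heights are bounded on $\Omega$, so \eqref{contract} forces $\Omega$ to have diameter zero. Thus $e^{-m}\tau$ converges in $C^\infty$ to an aligned steady state $P$ of degree $N$. It remains to identify $N$.

By \eqref{upper} and \eqref{top}, $P$ solves $\nu P''+iP'+VP=\lambda_NP$ in the upper half-plane, so its zeros are simple. If $N\ge1$, equation \eqref{ode} for the highest zero contains $2N-1$ hyperbolic cotangents, all greater than $1$. Therefore $\nu(2N-1)<1$, and this is also true if $N=0$.

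For an aligned configuration of degree $n$, the polynomial $z^n\tau$ has only negative roots. Its coefficients are thus positive and log-concave, and they are symmetric. Passing to the limit, our solution satisfies
$$0\le c_k\le c_{N+1},\qquad c_kc_N\le c_{N+1}^2,\qquad k\ge N+2 .$$
We insert these inequalities in \eqref{triangular}. The first one gives
$$|\dot c_{N+1}-\lambda_{N+1}c_{N+1}|\le v(t,0)\,c_{N+1}.$$
Since $c_{N+1}(0)>0$, we infer that $c_{N+1}(t)>0$ for all $t$. Moreover, $v(t,0)$ is bounded, and $c_{N+1}/c_N\to0$ by Proposition~\ref{exponent}. The second inequality then gives
$$\dot c_{N+1}=(\lambda_{N+1}+o(1))\,c_{N+1},\qquad t\to+\infty .$$
As $c_{N+1}=O(e^{(\lambda_N-\delta)t})$, we conclude that $\lambda_{N+1}<\lambda_N$. This means $\nu(2N+1)>1$. \qed

\section{Appendices}

\subsection{Appendix 1: The product formula}
Let $\tau=\sum c_kz^k$ be positive on $\T$, with $|c_k|\le Ce^{-ck^2}$, and let $m=\langle\log\tau\rangle$. The function $F(\zeta)=\sum c_k\zeta^k$ is holomorphic on $\C\setminus\{0\}$, and satisfies
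$$F(1/\overline\zeta)=\overline{F(\zeta)},\qquad\log|F(\zeta)|\le C(1+\log^2|\zeta|).$$
Let $1/p_j$ be its zeros outside the unit circle, repeated according to multiplicity and ordered by increasing modulus. Put $y_j=-\log|p_j|$. Since $F$ has winding number zero on the unit circle, Jensen's formula shows that the mean of $\log|F|$ on $|\zeta|=e^y$ is $m+\sum_j(y-y_j)_+$, for $y\ge0$. The number of indices with $y_j\le y$ is therefore $O(1+y)$, and $|p_j|\le Ce^{-cj}$.

It follows that $E(\zeta)=\prod_j(1-p_j\zeta)$ is entire, with $\log|E(\zeta)|\le C(1+\log^2|\zeta|)$. The quotient
$$\frac{F(\zeta)}{E(\zeta)\,\overline{E(1/\overline\zeta)}}$$
has no zero in $\C\setminus\{0\}$ and is positive on the unit circle. It is thus equal to $e^g$, with $g$ holomorphic on $\C\setminus\{0\}$. The circular means of $\log|F|$ and $\log|E|$ are bounded below. Together with the upper bounds, this shows that the mean of $|\Re g|$ on $|\zeta|=e^y$ is $O(1+y^2)$ for $y\in\R$. All the nonconstant Laurent coefficients of $g$ then vanish. Taking the mean on the unit circle, we obtain $\tau=e^m\prod_j|1-p_jz|^2$.

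\subsection{Appendix 2: A commutator estimate}
Since $|D|=2\Pi D-D$ and $D\tau=\tau D\log\tau$, we have
$$\mathcal N(\tau)=2Q(\tau,\log\tau),\qquad Q(f,g):=f\,\Pi(Dg)-\Pi(fDg).$$
In Fourier series,
$$Q(f,g)=\sum_{k,l}\big({\bf 1}_{l\ge0}-{\bf 1}_{k+l\ge0}\big)\,l\,\hat f(k)\hat g(l)\,z^{k+l}.$$
The two indicator functions differ only if $|k+l|\le|k|$. In that case $(1+|k+l|)|l|\le(1+|k|)(1+|l|)$. Hence
$$\|Q(f,g)\|_{\mathcal W}\le\|f\|_{\mathcal W}\|g\|_{\mathcal W}.$$
The complexification of $\mathcal W$ is a Banach algebra in which the spectrum of a function is its range. By the holomorphic functional calculus, $\tau\mapsto\log\tau$ is smooth on the open set of positive functions of $\mathcal W$. The same is therefore true of $\mathcal N$.

\end{document}
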